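# Simple drawings contain plane paths of almost linear length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every simple drawing of $K_n$ contains a noncrossing path with $n^{1-o(1)}$ edges. The best previous bound was $\Omega(\log n/\log\log n)$. This settles, with the optimal exponent, the conjecture of Suk and Zeng that a polynomial bound holds. It also raises the guaranteed number of pairwise disjoint edges from $\Omega(\sqrt n)$ to $n^{1-o(1)}$. Both results hold for all simple drawings with $n^{2-o(1)}$ edges.

## 1. Introduction

A *simple topological graph*, or *simple drawing*, has points of the plane as vertices and Jordan arcs as edges. No edge passes through a vertex, and two edges have at most one common point, which is a common endpoint or a proper crossing. A subgraph is *plane* if no two of its edges cross. Logarithms are to base 2.

Rafla (1988) conjectured that every simple drawing of $K_n$ has a plane Hamiltonian cycle. Far less has been proved. The following are the best results I know; the literature is cited from memory.

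* **Plane paths in $K_n$.** Pach, Solymosi and Tóth (2003) obtained length $\Omega(\log^{1/6}n)$. Aichholzer, García, Tejel, Vogtenhuber and Weinberger [1] obtained $\Omega(\log n/\log\log n)$. Independently, Suk and Zeng [8] obtained $(\log n)^{1-o(1)}$, and conjectured that length $n^c$ is always possible for some absolute $c>0$.
* **Pairwise disjoint edges in $K_n$.** Suk (2013) obtained $\Omega(n^{1/3})$, and Ruiz-Vargas (2017) obtained $n^{1/2-o(1)}$. The record is $\Omega(\sqrt n)$ [1].
* **Dense simple drawings.** Fox, Pach and Suk [2] found $n^{\Omega(1/\log\log n)}$ pairwise disjoint edges. Fox and Pach (2012) found $n^c$ pairwise crossing edges for a small $c>0$.
* **Monochromatic paths.** Károlyi, Pach, Tóth and Valtr [5] found a monochromatic plane path of length $\Omega(n^{2/3})$ in every 2-edge-coloured straight-line drawing of $K_n$.

We improve all of these bounds.

**Theorem 1.** *There is an absolute constant $C$ such that every simple topological graph with $n\ge4$ vertices and at least $\delta n^2$ edges, $\delta>0$, contains a plane path with at least*
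$$n\cdot 2^{-C\sqrt{\log n\,\cdot\,\log(\delta^{-1}\log n)}}$$
*edges. It also contains at least this many pairwise crossing edges.*

**Corollary 2.**

1. *Every simple drawing of $K_n$ contains a plane path, and a set of pairwise disjoint edges, of size $n/2^{O(\sqrt{\log n\log\log n})}$.*
2. *Every simple drawing with $n^{2-o(1)}$ edges contains both structures with size $n^{1-o(1)}$. In particular, this holds for the largest colour class in any edge-colouring of a simple drawing of $K_n$ with $n^{o(1)}$ colours.*
3. *Every simple drawing of $K_n$ contains a plane cycle of length at least $n^{1/2-o(1)}$.*

*Proof.* For 1 and 2, apply the theorem and take every other edge of the path. For 3, extend the path to a maximal plane subgraph. Every maximal plane subgraph of a simple drawing of $K_n$ is 2-connected [4]. By a theorem of Dirac (1952), a 2-connected graph with a path of length $\ell$ has a cycle of length at least $\sqrt\ell$. ∎

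I do not prove a linear bound, or Rafla's conjecture itself.

**Method.** Pach, Rubin and Tardos [7] found $n^{1-o(1)}$ pairwise crossing, or pairwise evading, edges in dense *straight-line* graphs. Their key idea is to find two vertex sets that are almost totally ordered as seen from each other, cut them into blocks, and recurse on pairs of blocks. The error stays small because a badly ordered pair of vertices survives in only boundedly many subproblems.

We use that scheme with three new ingredients:

* Planar separators and winding numbers replace lines and convex hulls.
* A forbidden drawing of $K_{2,3}$ supplies transitivity of the orders.
* A potential argument joins the paths found in different subproblems.

**Conventions and tools.** As usual, we may assume that edges are polygonal and that no three share an interior point. Auxiliary arcs are polygonal and meet the edges in finitely many points. The two *sides* of a simple closed curve are the components of its complement. We use three published results.

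* **(T1) Divisions** (Frederickson [3]). If a planar graph has at most $N$ vertices and $1\le z\le N$, there is a set $S$ of $O(N/\sqrt z)$ vertices such that each component left by deleting $S$ has $O(z)$ vertices and $O(\sqrt z)$ neighbours in $S$.
* **(T2) Fundamental-cycle separators** (Lipton and Tarjan [6, proof of Lemma 2]). In a planar graph with nonnegative vertex weights and a rooted spanning tree, there are two tree paths from the root whose deletion leaves components each having at most $2/3$ of the total weight.
* **(T3) The Crossing Lemma** (Ajtai, Chvátal, Newborn and Szemerédi; Leighton). A drawing with $n$ vertices and $M\ge4n$ edges has at least $M^3/(64n^2)$ crossings.

## 2. Split graphs

A *split graph* is a bipartite simple topological graph with vertex classes $A,B$ and the following extra data. Each vertex $v$ has a linear order $<_v$ on its set $E(v)$ of incident edges. There are two antisymmetric real functions $F_A,F_B$ on ordered pairs of distinct edges. For $X\in\{A,B\}$ we require:

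* **(S1)** Edges $e,f$ cross if and only if $F_A(e,f)\ne F_B(e,f)$.
* **(S2)** If $v\in X$ and $e<_v f$, then $F_X(e,f)=-\frac12$.
* **(S3)** For distinct $v,w\in X$ there are a constant $c$ and nondecreasing functions $x:E(v)\to\{0,1\}$ and $y:E(w)\to\{0,1\}$ such that
$$F_X(e,f)=c+x(e)-y(f)\qquad(e\in E(v),\ f\in E(w)).$$

Informally, $F_X(e,f)=-\frac12$ says that $e$ is below $f$ at the $X$ end. Adjacent edges do not cross, so
$$e<_v f\quad\Longrightarrow\quad F_A(e,f)=F_B(e,f)=-\tfrac12. \tag{1}$$

A pair of distinct vertices $v,w\in X$ is *unstable* if $F_X$ takes more than one value on $E(v)\times E(w)$, and *stable* otherwise. Subgraphs of split graphs are split, and stable pairs remain stable in them.

An *$(m,d,\varepsilon)$-system* is a split graph with $|A|,|B|\le m$, at least $dm^2$ edges, and at most $\varepsilon m^2$ unstable pairs in total. This is our substitute for the nearly avoiding pairs of [7].

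**Proposition 3.** *There is an absolute $c_0>0$ with the following property. Let $G$ be a simple topological graph with $n\ge4$ vertices and at least $\delta n^2$ edges, and put $\delta_0=\delta/(2^{13}\log^2n)$. If $0<\varepsilon\le c_0\delta_0^2$ and $m$ is an integer with $1\le m\le\varepsilon^{10}n$, then some subgraph of $G$ can be made into an $(m,\delta_0,2\varepsilon)$-system.*

**Proposition 4.** *Let $1/\eta\ge2^7$ and $k\ge\eta^{-6}$ be powers of two, and let $s\ge2$ be an integer. Every $(k^s,\,5s\eta,\,\eta^{6s+6}/k^2)$-system contains a plane path with at least $(\eta^6k)^{s-2}$ edges, and at least that many pairwise crossing edges.*

*Proof of Theorem 1.* Put $\Lambda=\log(\delta^{-1}\log n)$ and $s=\lfloor\sqrt{\log n/\Lambda}\rfloor$. We may assume that $s$ exceeds a large absolute constant. Otherwise, for large $C$, a single edge proves the theorem.

Let $\eta$ be the largest integer power of two with $5s\eta\le\delta_0$. Then $\eta\le2^{-7}$ and $\log(1/\eta)=O(\Lambda)$. Let $k$ be the largest integer power of two with
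$$k^{s+20}\le2^{-10}\eta^{60s+60}n.$$
Then $\log k=\frac{\log n}{s+20}-O(\Lambda)$. Since $\log n\ge s^2\Lambda$ and $s$ is large, $k\ge\eta^{-6}$.

Proposition 3 applies with $m=k^s$ and $\varepsilon=\eta^{6s+6}/(2k^2)$. Proposition 4 then gives both structures, with size at least $\ell$, where
$$\log\ell=(s-2)\bigl(\log k-6\log(1/\eta)\bigr)\ge\log n-O\!\left(\frac{\log n}{s}+s\Lambda\right).$$
The error term is $O(\sqrt{\Lambda\log n})$. ∎

## 3. Proof of Proposition 3

Fix $G,\varepsilon,m$ as in the proposition. Let $V$ be the vertex set and put $r=\lceil n/m\rceil$.

### 3.1 Threading the vertices

**Lemma 5.** *There are $r$ pairwise disjoint simple arcs, called threads, that cover $V$ and contain at most $m$ vertices each, such that the number of intersecting edge–thread pairs is $O(n^2\sqrt r)$.*

*Proof.* Put $n^2$ extra points on each edge. Let $P$ be the plane graph whose *nodes* are the vertices, crossings and extra points, and whose *links* are the pieces of edges between consecutive nodes. The graph $P-V$ has at most $n^4$ nodes. Apply (T1) to it with $N=n^4$ and $z=n^4/r$, obtaining a set $S$ of size $O(n^2\sqrt r)$.

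The *parts* are the components of $P-V-S$ and the single nodes of $S\cup V$. Let $w(Q)$ count the edges of $G$ having a node in the part $Q$. An edge with $j$ nodes in $S$ meets at most $2j+3$ parts, and a node outside $V$ lies on at most two edges. Hence
$$\sum_Q w(Q)=O(n^2\sqrt r).$$
An edge meeting a component $Q$ either passes through a neighbour of $Q$ in $S$, or has all its interior nodes in $Q$. There are $O(n^2/\sqrt r)$ edges of the first kind and at most $2|Q|/n^2=O(n^2/r)$ of the second. Single nodes have $w\le n$. Thus
$$\max_Q w(Q)=O(n^2/\sqrt r).$$

Add links inside faces to make $P$ connected. Choose a spanning tree containing a spanning tree of every part. Thicken it, using small discs around nodes and thin strips along links. The boundary is a simple closed curve $\Gamma$. It runs along part of the boundary of every disc, and it meets an edge of $G$ only on the discs of that edge's nodes.

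For each $v\in V$, mark a point of $\Gamma$ on the disc of $v$, off the edges. Choose disjoint subarcs $\Gamma_1,\dots,\Gamma_r$ covering the marked points, with at most $m$ on each. Say that $\Gamma_i$ *visits* $Q$ if it meets the disc of a node of $Q$, and let $d(Q)$ count the subarcs visiting $Q$.

The bipartite graph of visits is planar: draw the visits as radii of discs, and contract each $\Gamma_i$ and the tree of each part. A simple bipartite planar graph has at most twice as many edges as vertices. Applying this to the subarcs and the parts with $d(Q)\ge3$ gives $\sum_Q\max(d(Q)-2,0)\le2r$.

Finally, reroute the subarcs inside the disc of each $v\in V$, so that they pass through $v$ in place of its marked point. These are the threads. The number of intersecting edge–thread pairs is at most
$$\sum_Q d(Q)w(Q)\le2\sum_Qw(Q)+2r\max_Qw(Q)=O(n^2\sqrt r).\qquad∎$$

### 3.2 Making the stars thin

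Write $\tau(v)$ for the thread containing $v$. At each vertex fix a *cut direction*, different from the directions of its edges. It cuts the cyclic order of these edges into a linear order.

Let $e=vw$ with $\tau(v)\ne\tau(w)$. Travelling from $v$, the first point on $\tau(w)$ divides $e$ into two closed subarcs: its *stem from $v$* and its *tail at $w$*. The tail may be the single point $w$.

Suppose that two edges $e,f$ at $v$ end on the same thread $\tau\ne\tau(v)$. Their stems from $v$ and a subarc of $\tau$ form a simple closed curve. Let $\Delta_v(e,f)$ be the side of this curve that does not contain the points close to $v$ in the cut direction.

**Lemma 6.** *Let $E_v$ be a set of edges from $v$ to vertices outside $\tau(v)$, each meeting at most $\varepsilon^3n/m$ threads. There is a subset $E'_v$ with*
$$|E'_v|\ge\frac{|E_v|}{16\log n}-3\varepsilon n$$
*and the following properties.*

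1. *The regions $\Delta_v(e,f)$, for $e,f\in E_v'$ ending on a common thread, together contain at most $\varepsilon m$ vertices of $\tau(v)$.*
2. *For each $e=vw\in E'_v$, at most $\varepsilon n^2$ edges of $G$ that miss $\tau(w)$ cross the tail of $e$ at $w$.*

*Proof.* For $K\subseteq E_v$, let $U(K)$ be the union of the edges in $K$ and the threads containing their far endpoints, with the point $v$ removed. The components of $U(E_v)$ partition $E_v$ into *groups*.

*Step 1: making the groups small.* Suppose that a group $K$ has more than $\varepsilon^2n$ edges. Regard $U(K)\cup\{v\}$ as a plane graph whose nodes are $v$ and the points where its edges meet its threads, ignoring loose ends of threads. The edges of $K$ form a spanning tree rooted at $v$. Give their far endpoints weight 1 and all other nodes weight 0.

The two paths given by (T2) lie in edges $e_1,e_2\in K$. Delete every edge of $K$ whose far endpoint is on a thread met by $e_1$ or $e_2$. This deletes at most $2\varepsilon^3n$ edges, including $e_1,e_2$. For the remainder $K'$, the set $U(K')$ misses $e_1\cup e_2$. So $K'$ falls into new groups of size at most $2|K|/3$.

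Repeat until every group has size at most $\varepsilon^2n$. For each $i\ge0$, the processed groups with sizes in $\bigl((3/2)^i\varepsilon^2n,\,(3/2)^{i+1}\varepsilon^2n\bigr]$ are pairwise disjoint. Thus there are at most $\sum_i(2/3)^i\varepsilon^{-2}=3\varepsilon^{-2}$ steps, and at most $6\varepsilon n$ edges are lost.

*Step 2: passing to intervals.* Classify the groups by size into the ranges $[2^i,2^{i+1})$, and keep the class with the most edges. This keeps at least a $1/(2\log n)$ fraction of the edges. Suppose the class has $g$ groups. From now on these groups, and their pairwise disjoint connected sets $U(K)$, are fixed.

In the linear order at $v$, no two groups alternate as $K,K',K,K'$. Otherwise a simple closed curve in $U(K)\cup\{v\}$ would separate two points of $U(K')$. A sequence on $g$ symbols without such an alternation has at most $2g-1$ maximal constant runs (the Davenport–Schinzel bound of order two). So at least $g/2$ groups have at most two runs.

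For each such group $K$ keep a longest run $K^0$, and discard all other edges. This keeps at least $1/8$ of the edges of the class.

*Step 3: pockets.* The *pockets* of such a group $K$ are the following open regions.

* The regions $\Delta_v(e,f)$, for $e,f\in K^0$ ending on a common thread.
* For $e=vw\in K^0$, take a subarc of $e$ between two consecutive intersections with $\tau(w)$, and close it up along $\tau(w)$. The side of this simple closed curve not containing $v$ is a pocket.

A pocket $\Delta$ of $K$ does not contain $v$, and its boundary lies in $U(K)\cup\{v\}$. For $K'\ne K$, the connected set $U(K')$ misses this boundary. It also has points near $v$ outside $\Delta$; for the first kind of pocket, this holds because $K^0$ is a run. Therefore $U(K')$ misses the closure of $\Delta$.

Consequently, pockets $\Delta,\Delta'$ of different groups $K,K'$ are disjoint. Indeed, $\Delta'$ is connected and misses $\partial\Delta$, so it is disjoint from $\Delta$ or contained in it. Containment would put $\partial\Delta'\setminus\{v\}\subseteq U(K')$ in the closure of $\Delta$.

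Discard each group whose pockets together contain more than $\varepsilon n$ vertices of $G$, or more than $\varepsilon m$ vertices of $\tau(v)$. By disjointness there are at most $2/\varepsilon$ such groups, with at most $2\varepsilon n$ edges in total. The remaining set $E_v'$ has the required size and satisfies 1.

An edge that misses $\tau(w)$ and crosses the tail of $e=vw$ meets the boundary of some pocket of the second kind exactly once, and crosses it there. So it has an endpoint in a pocket of the group of $e$. There are at most $\varepsilon n\cdot n$ such edges, which proves 2. ∎

### 3.3 Selecting two threads

Since $r\le2n/m$ and $\sqrt{m/n}\le\varepsilon^5$, Lemma 5 gives at most $\varepsilon^4n^3/m$ intersecting edge–thread pairs if $c_0$ is small. Delete the edges that

* meet more than $\varepsilon^3n/m$ threads, or
* have an endpoint on a thread met by more than $\varepsilon n^2$ edges, or
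* have both endpoints on one thread.

Each kind comprises at most $\varepsilon n^2$ edges.

Label the threads *left* and *right* so that at least half of the remaining edges join a left thread to a right thread, and keep only those edges. Apply Lemma 6 at every left vertex, and then to the surviving edges at every right vertex. Its two properties are preserved when edges are deleted. At least $(16\delta_0-5\varepsilon)n^2$ edges survive, and each tail of each survivor is crossed by at most $2\varepsilon n^2$ edges.

If the two tails of a survivor intersect, they cover it, so it has at most $4\varepsilon n^2$ crossings. By (T3), the number of such edges is at most $\max(4n,12\sqrt\varepsilon\,n^2)=12\sqrt\varepsilon\,n^2$. Delete them. For small $c_0$, at least $5\delta_0n^2$ edges remain.

There are at most $r^2/4\le(n/m)^2$ left–right pairs of threads. So some pair $\alpha,\beta$, with vertex sets $A,B$, is joined by a set $E$ of at least $5\delta_0m^2$ remaining edges. Direct these edges from $A$ to $B$. Since the two tails of each edge are disjoint,
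$$\text{for }ab\in E,\text{ the tail at }b\text{ misses }\alpha\text{ and the tail at }a\text{ misses }\beta. \tag{2}$$

### 3.4 Constructing $F_A$ and $F_B$

Apply a piecewise linear homeomorphism of the plane that puts $\alpha$ in the open left half-plane and $\beta$ in the open right half-plane. By further homeomorphisms supported near the vertices, arrange that the edges at each $a\in A$ leave to the right, with the cut direction in the angle that contains the leftward direction. Arrange the mirror image at each $b\in B$. After a small rotation, all vertices and bends have different heights.

Let $<_v$ order the edges near $v$ from bottom to top. For distinct edges $e=ab$ and $e'=a'b'$, put $\sigma_A(e,e')=\frac12$ if $a$ is higher than $a'$, or if $a=a'$ and $e>_a e'$. Otherwise put $\sigma_A(e,e')=-\frac12$. Define $\sigma_B$ in the same way using $b,b'$.

Let $L(e,p)$ and $R(e,p)$ be the signed numbers of crossings of $e$ with the open horizontal rays going left and right from the point $p$. Upward crossings count $+1$ and downward crossings count $-1$. Let $\chi(e,e')$ be $+1$ if $e'$ crosses $e$ from the left of $e$ to its right, $-1$ if it crosses the other way, and $0$ if they do not cross.

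We claim that
$$\chi(e,e')=\bigl[\sigma_B(e,e')-R(e,b')+R(e',b)\bigr]-\bigl[\sigma_A(e,e')+L(e,a')-L(e',a)\bigr]. \tag{3}$$
This is a winding-number identity of the kind familiar from the work of van Kampen and Tutte.

To prove it, suppose first that the four endpoints are distinct. Write $h$ for height. Counting the crossings of $e$ with the horizontal line through a generic point $p$ gives
$$W(p):=\tfrac12\operatorname{sgn}(h(a)-h(p))+L(e,p)=\tfrac12\operatorname{sgn}(h(b)-h(p))-R(e,p).$$
These two expressions show that $W$ changes only across $e$, the left ray from $a$, and the right ray from $b$. It increases by 1 when $p$ crosses $e$ from its left to its right, or crosses one of the two rays downwards. Moving $p$ along $e'$ gives
$$W(b')-W(a')=\chi(e,e')-L(e',a)-R(e',b),$$
which is (3). If the edges share an endpoint, shorten both slightly there, so that their new ends lie on a common vertical line. This changes no term of (3), and the previous case applies.

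For $e=ab$, $p\in A$ and $q\in B$, define
$$u_A(e,p)=L(e,p)-L(e,a),\qquad u_B(e,q)=R(e,b)-R(e,q).$$

**Lemma 7.** *Let $X\in\{A,B\}$, let $v,p\in X$ be distinct, and let $e<_v f$. Then $u_X(f,p)-u_X(e,p)$ equals $1$ if $p\in\Delta_v(e,f)$, and equals $0$ otherwise.*

*Proof.* Reflecting in the vertical axis and reversing the edges exchanges the two cases, so assume $X=A$. Let $Z$ be the closed curve that follows $e$, then $\beta$, then $f$ backwards. Let $v^-$ be a point just to the left of $v$. Left rays from points of $A$ miss $\beta$, so
$$u_A(f,p)-u_A(e,p)=\operatorname{wind}(Z,p)-\operatorname{wind}(Z,v^-).$$
The curve $Z$ is the sum of the simple closed curve $J=\partial\Delta_v(e,f)$ and two closed curves, each consisting of a tail at a vertex of $B$ and a subarc of $\beta$. By (2), these two curves miss the connected set $\alpha$. Each therefore has the same winding number at $p$, at $v$ and at $v^-$.

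So we may replace $Z$ by $J$. The region $\Delta_v(e,f)$ lies to the left of $J$, and $v^-$ lies to its right. The lemma follows. ∎

For $e=ab$ and $e'=a'b'$, set
$$H_A(e,e')=\sigma_A(e,e')+u_A(e,a')-u_A(e',a),$$
$$H_B(e,e')=\sigma_B(e,e')+u_B(e,b')-u_B(e',b).$$
These functions are antisymmetric and take values in $\mathbb Z+\frac12$. They satisfy (S2) by definition and (S3) by Lemma 7. With $\theta(e)=L(e,a)+R(e,b)$, identity (3) becomes
$$\chi(e,e')=H_B(e,e')-H_A(e,e')-\theta(e)+\theta(e'). \tag{4}$$

It remains to remove $\theta$. Fix an edge $e_0\in E$. By (S2) and (S3), each vertex $v\in X$ has an integer $\lambda(v)$ such that $H_X(e,e_0)\in\{\lambda(v)-\frac12,\lambda(v)+\frac12\}$ for all edges $e\ne e_0$ at $v$. Take $\lambda=0$ at both ends of $e_0$. By (4), for every $e=ab\in E$,
$$\theta(e)+\lambda(a)-\lambda(b)-\theta(e_0)\in\{-2,-1,0,1,2\}.$$
Keep the edges with the most frequent value. There are at least $\delta_0m^2$ of them. On these edges define
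$$F_A(e,e')=H_A(e,e')-\lambda(a)+\lambda(a'),\qquad F_B(e,e')=H_B(e,e')-\lambda(b)+\lambda(b').$$
Properties (S2) and (S3) are preserved, and (4) becomes $\chi=F_B-F_A$. This gives (S1).

By Lemma 7, a pair $\{v,p\}$ can be unstable only if $p$ lies in some region $\Delta_v(e,f)$, or $v$ lies in some region $\Delta_p(e,f)$. By Lemma 6, each vertex class therefore contains at most $\varepsilon m^2$ unstable pairs. This proves Proposition 3. ∎

## 4. Proof of Proposition 4

Fix $\eta$ and $k$ as in the proposition.

### 4.1 Partial orders

**Lemma 8.** *Let $\{b_-,b_+\}\subseteq B$ be a stable pair in a split graph. Let $A'\subseteq A$ be a nonempty set of common neighbours of $b_-,b_+$, with $ab_-<_a ab_+$ for every $a\in A'$. Let $I(a)$ be the closed interval of $E(a)$ from $ab_-$ to $ab_+$. For distinct $a,a'\in A'$, write $a\prec' a'$ if $F_A=-\frac12$ throughout $I(a)\times I(a')$.*

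*Then $\prec'$ is a strict partial order on $A'$ in which every stable pair is comparable. The same holds with $A$ and $B$ exchanged.*

*Proof.* By (1), $F_A(ab_-,a'b_-)=\pm\frac12$, so stable pairs are comparable. Asymmetry follows from the antisymmetry of $F_A$. By (1) and the stability of $\{b_-,b_+\}$,
$$F_B(ab_-,a'b_+)=-\tfrac12\qquad\text{for all }a,a'\in A'. \tag{5}$$

Suppose that $a_1\prec'a_2\prec'a_3$. By (1), the edges from $a_1,a_2,a_3$ appear in this order at both $b_-$ and $b_+$. Hence
$$F_A(a_1b_-,a_3b_-)=F_A(a_1b_+,a_3b_+)=-\tfrac12.$$
Take $x,y$ from (S3) for the pair $a_1,a_3$. Then
$$x(a_1b_+)-x(a_1b_-)=y(a_3b_+)-y(a_3b_-)\in\{0,1\}.$$
If this number is 0, then $x$ and $y$ are constant on $I(a_1)$ and $I(a_3)$ by monotonicity. Thus $a_1\prec'a_3$, as required.

Suppose it is 1. Then $F_A(a_1b_+,a_3b_-)=\frac12$ and $F_A(a_1b_-,a_3b_+)=-\frac32$. Together with (5) and (S1), this determines all crossings among the six edges $a_ib_\pm$. With indices modulo 3, the edge $a_ib_+$ crosses $a_{i+1}b_-$ at a point $z_i$, and there are no other crossings.

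Following these edges gives a simple closed curve $a_1z_1a_2z_2a_3z_3a_1$. Because the crossing at $z_i$ is proper, the two remaining arcs from $z_i$, which lead to $b_-$ and $b_+$, leave on the same side of this curve. They do not meet the curve again. Thus $b_-$, $b_+$ and all six remaining arcs lie on one side. Join a new point on the other side to $z_1,z_2,z_3$. This gives a plane drawing of $K_{3,3}$, a contradiction. ∎

The next lemma is essentially Lemma 2.1 of [7].

**Lemma 9.** *Let $m=km'$, where $m'$ is a positive integer, and let $\gamma>0$. A poset with at most $m$ elements and at most $\gamma m^2$ incomparable pairs contains $m'$-element blocks $P_1\prec\dots\prec P_p$ covering all but at most $m/k+4m\sqrt{\gamma k}$ elements.*

*Proof.* Put $T=m\sqrt{\gamma/k}$. Delete the at most $2\gamma m^2/T$ elements that are incomparable with more than $T$ others. In a linear extension of the rest, every element between two incomparable elements is incomparable with one of them. So at most $2T-2$ elements lie between them.

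Alternately take $m'$ elements as a block and skip $\lfloor2T\rfloor$ elements, until fewer than $m'$ remain. The blocks are ordered as required, and at most $2\gamma m^2/T+2Tk+m'$ elements are unused. ∎

### 4.2 Decomposing a system

A strict partial order $\prec$ on $A$ is *compatible* with a split graph if $a\prec a'$ implies $F_A=-\frac12$ throughout $E(a)\times E(a')$. Compatibility on $B$ is defined in the same way.

An *ordered $(m,d,\varepsilon)$-system* is an $(m,d,\varepsilon)$-system together with a compatible order on $A$ having at most $k\varepsilon m^2$ incomparable pairs.

**Lemma 10.** *Let $m=km'$ with $m'$ a positive integer, let $d\ge5\eta$, and let $0<\varepsilon\le\eta^{12}/k^2$. Every $(m,d,\varepsilon)$-system has a subgraph, with edge set $\hat E$ and compatible orders $\prec'$ on both classes, satisfying the following.*

1. *Its classes are unions of $m'$-element blocks $A_1\prec'\dots\prec'A_p$ and $B_1\prec'\dots\prec'B_q$, where $p,q\le k$. If the original system is ordered by $\prec$, then also $A_1\prec\dots\prec A_p$.*
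2. *Call the subgraph between $A_i$ and $B_j$ the cell $(i,j)$. After any deletion of at most $\eta^5m^2/8$ edges from $\hat E$, at least $2\eta^6k^2$ cells are ordered $(m',\,d-5\eta,\,\varepsilon/\eta^6)$-systems under $\prec'$.*

*Proof.* *Finding the orders.* Note that $\eta m$ is an integer. Call an edge *central* if at neither endpoint it is among the first $\eta m$ or the last $\eta m$ edges. There are at least $(d-4\eta)m^2$ central edges.

For the following random choice, pad both classes to size $m$ with isolated vertices. Choose $b_-,b_+\in B$ and $a_-,a_+\in A$ uniformly and independently. Let $A'$ consist of the vertices $a$ of degree at least $2\eta m$ for which $ab_-$ is one of the first $\eta m$ edges at $a$ and $ab_+$ is one of the last $\eta m$. Define $B'$ symmetrically, using $a_-,a_+$.

Each vertex of degree at least $2\eta m$ is selected with probability $\eta^2$, and the sets $A',B'$ are independent. Let $E'$ be the set of central edges between $A'$ and $B'$, and put
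$$Y=|E'|-(d-5\eta)|A'||B'|.$$
Then $\mathbb EY\ge\eta^5m^2$, and always $Y\le m^2$. The probability that $\{a_-,a_+\}$ or $\{b_-,b_+\}$ is an unstable pair is at most $2\varepsilon$. So there is an outcome in which neither is unstable and $Y\ge\eta^5m^2/2$. Fix it. Since $A'$ and $B'$ are nonempty, $a_-\ne a_+$ and $b_-\ne b_+$.

Lemma 8 gives orders $\prec'$ on $A'$ and $B'$ with at most $\varepsilon m^2$ incomparable pairs in total. They are compatible with $E'$, because central edges lie in the intervals of that lemma. If an order $\prec$ is given, then $\prec'$ extends it on $A'$.

*Choosing the blocks.* Apply Lemma 9 with $\gamma=k\varepsilon$ to $A'$ and $B'$. On $A'$ use $\prec$ if it is given, and in all other cases use $\prec'$. At most $5\eta^6m$ vertices of each set are left uncovered. Let $\hat E$ consist of the edges of $E'$ between covered vertices. We lose at most $10\eta^6m^2\le\eta^5m^2/8$ edges, and assertion 1 holds.

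*Counting dense cells.* After the deletion in assertion 2, let $n_{ij}$ be the number of edges in cell $(i,j)$. The bound on $Y$ gives
$$\sum_{i,j}\bigl(n_{ij}-(d-5\eta)m'^2\bigr)\ge\eta^5m^2/4.$$
Each term is at most $m'^2$. Hence at least $\eta^5k^2/4\ge32\eta^6k^2$ cells have at least $(d-5\eta)m'^2$ edges.

*Counting errors.* By compatibility and (1), the edges of $\hat E$ at any vertex are ordered consistently with the blocks containing their other endpoints. So each monotone function $x$ or $y$ in (S3) is nonconstant within at most one cell. An unstable pair therefore remains unstable in at most two cells. It follows that at most $2\eta^6k^2$ cells have more than $(\varepsilon/\eta^6)m'^2$ unstable pairs.

A $\prec'$-incomparable pair belongs to at most $k$ cells. So at most $\eta^6k^2$ cells have more than $k(\varepsilon/\eta^6)m'^2$ incomparable pairs. Removing both kinds of exceptional cell from the dense cells proves assertion 2. ∎

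### 4.3 The induction

Given a compatible order $\prec$ on $A$, an *anchored path* is a plane path from a vertex $a\in A$ to a different vertex $a'\in A$, all of whose $A$-vertices $v$ satisfy $a\preceq v\preceq a'$.

Put $\kappa=\eta^6k$, a positive integer. A *level-$t$ system* is a $(k^t,\,5t\eta,\,\eta^{6t+6}/k^2)$-system. For $t\ge2$, Lemma 10 applies to any level-$t$ system, and the cells it provides are ordered level-$(t-1)$ systems. Proposition 4 therefore follows from the next lemma with $t=s-1$.

**Lemma 11.** *For $t\ge1$, every ordered level-$t$ system contains an anchored path with at least $\kappa^{t-1}$ edges, and at least $\kappa^{t-1}$ pairwise crossing edges.*

*Proof.* Let $t=1$. Some $b\in B$ has at least $5\eta k$ neighbours. They form at least $5\eta k-1$ pairs, while at most $\eta^{12}k$ pairs are incomparable. A comparable pair of neighbours gives an anchored path through $b$. A single edge gives the crossing family.

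Now let $t\ge2$. Apply Lemma 10 with $m=k^t$ and $m'=k^{t-1}$.

**Crossing edges.** At least $2\eta^6k^2$ cells are ordered level-$(t-1)$ systems, so at least $\kappa$ of them have the same value of $i+j$. Take edges $e,f$ in two of these cells, $(i,j)$ and $(i',j')$ respectively, with $i<i'$. Then $j>j'$, so $F_A(e,f)=-\frac12$ and $F_B(e,f)=\frac12$. Hence $e$ and $f$ cross. The union of the crossing families given by induction in these cells has the required size.

**The path.** We proceed in three steps.

*Step 1: staircases.* A *piece* is a directed path within one cell, of one of two kinds:

* a single edge, in either direction;
* a *long piece*, meaning a path with at least $\kappa^{t-2}$ edges that is anchored with respect to $\prec'$, directed from its least to its greatest $A$-vertex.

A *staircase* is a concatenation of pieces that obeys the following rule. When consecutive pieces are joined at a vertex of $A$, the cell index $j$ strictly increases. When they are joined at a vertex of $B$, the cell index $i$ strictly increases.

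We claim that every staircase is a plane path. Let $P,P'$ be consecutive pieces joined at $z$. In the class containing $z$, all vertices of $P$ are $\preceq' z$ and all vertices of $P'$ are $\succeq' z$. (If $z\in B$, both pieces are single edges.) In the other class, all vertices of $P$ strictly precede all vertices of $P'$.

Every piece meets both classes. By transitivity, a vertex of an earlier piece is therefore $\preceq'$ every vertex of the same class in a later piece. Equality forces that vertex to be the junction at every step between the two pieces. As each piece has distinct ends, the two pieces are then consecutive. Thus the staircase is a path.

Nonadjacent edges in an earlier and a later piece have $F_A=F_B=-\frac12$ by compatibility, so they do not cross. Each piece is itself plane. This proves the claim.

*Step 2: reserving the ends.* Let $ab$ be an edge in cell $(i,j)$. A *lead-in* for it is a path $a_0b_0a$ in $\hat E$, with $a_0$ in a block before $A_i$ and $b_0$ in a block before $B_j$. A *lead-out* is a path $ab_1a_1$, defined in the same way with later blocks.

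At most $2mm'$ edges have no lead-in. To see this, first mark, at each $b$, its edges to the earliest block in which it has a neighbour. Then mark, at each $a$, its unmarked edges to the earliest block to which it has an unmarked edge. At most $2mm'$ edges are marked, and every unmarked edge has a lead-in.

The same bound holds for lead-outs. Let $E^*$ be the set of edges having both. Then $|\hat E\setminus E^*|\le4mm'$.

It suffices to find a staircase in $E^*$ that starts in $A$ and has at least $\kappa$ long pieces. Indeed, truncate it after its last long piece, and add a lead-in for its first edge and a lead-out for its last edge. The result is a staircase with at least $\kappa^{t-1}$ edges. Its first vertex lies in an earlier block than all its other $A$-vertices, and its last vertex lies in a later block than all the others. By Lemma 10(1), it is anchored with respect to the original order $\prec$.

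*Step 3: a potential argument.* Suppose that every staircase in $E^*$ starting in $A$ has fewer than $\kappa$ long pieces. Among these staircases, define:

* $\varphi(a,j)$ as the largest number of long pieces in one that ends at $a$ and whose last cell has second index at most $j$;
* $\psi(b,i)$ as the largest number of long pieces in one that ends at $b$ and whose last cell has first index at most $i$.

An empty maximum is 0. Both functions are nondecreasing in their second argument and take values in $\{0,\dots,\kappa-1\}$.

For an edge $ab\in E^*$ in cell $(i,j)$, appending that edge gives
$$\psi(b,i)\ge\varphi(a,j-1),\qquad\varphi(a,j)\ge\psi(b,i-1). \tag{6}$$
For a long piece in $E^*$ from $a$ to $a'$ in cell $(i,j)$, appending that piece gives
$$\varphi(a',j)\ge\varphi(a,j-1)+1. \tag{7}$$

Delete an edge $ab\in E^*$ in cell $(i,j)$ if $\varphi(a,j)>\varphi(a,j-1)$ or $\psi(b,i)>\psi(b,i-1)$. Each vertex has fewer than $\kappa$ such jumps, and each jump deletes at most $m'$ edges. Including $\hat E\setminus E^*$, the number of edges removed from $\hat E$ is at most
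$$4mm'+2\kappa mm'\le6\eta^6m^2\le\eta^5m^2/8.$$
By Lemma 10(2), some cell $(i,j)$ is still an ordered level-$(t-1)$ system. By induction, its surviving edges contain a long piece, say from $a$ to $a'$.

For every surviving edge $vb$ of this cell, (6) and the absence of jumps give
$$\varphi(v,j)=\varphi(v,j-1)\le\psi(b,i)=\psi(b,i-1)\le\varphi(v,j).$$
So all these values are equal. Following the long piece edge by edge, we obtain $\varphi(a',j)=\varphi(a,j-1)$, contradicting (7). ∎

This proves Proposition 4 and completes the proof of Theorem 1.
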